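# The Mixing Time of an Arbitrary Random Walk on $\mathbb F_2^m$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a random walk on $\mathbb F_2^m$ whose steps are independent copies of an arbitrary random vector $X$. Each quotient $\mathbb F_2^m/V$ gives a lower bound on the total variation mixing time, because the walk must produce $\operatorname{codim}V$ bits there and each step supplies at most $H(X \bmod V)$. Let $N$ be the largest ratio of these two quantities. We prove that the mixing time is between $N/6$ and $O(N\log(2N)\log(2m))$ for every step distribution. Both bounds are attained, the upper one for all $m$ and all $N\ge2$. By comparison, the general spectral and $\ell^2$ estimates can be wrong by a power of $m$. The main technical result is a formula for the entropy of a sum of $n$ independent random vectors in terms of the individual summands, accurate up to a logarithmic factor in $n$ that cannot be removed from it. The proofs combine polarization with the polynomial Freiman–Ruzsa theorem. We give applications to (i) mixing in nearly diameter time, (ii) sums of dependent random vectors, and (iii) Freiman-type theorems for summands of very different entropies.

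## 1 Introduction

Finding the number of steps that a random walk on a finite group needs to approach the uniform distribution is a basic problem in discrete probability [Dia88, LP17]. The group $G=\mathbb F_2^m$ is one of its standard settings. Sharp answers are known for structured walks, such as the nearest-neighbour walk on the hypercube, and for walks whose generators are chosen at random [Wil97, HO21]. This paper concerns a step distribution that is given and completely arbitrary.

**Definition 1.1 (Mixing time).** Let $X$ be a random vector in $G=\mathbb F_2^m$, where $m\ge1$. Let $S_n$ be the sum of $n$ independent copies of $X$, and let $U$ be uniform on $G$. We write $t_{\rm mix}(X,\varepsilon)$ for the least $n$ with $\mathrm{TV}(S_n,U)\le\varepsilon$, and set $t_{\rm mix}(X):=t_{\rm mix}(X,1/4)$.

Three classical estimates apply to every $X$. The relaxation time $t_{\rm rel}$, which depends on the largest nontrivial Fourier coefficient of $X$, is a lower bound up to constants. So is $m/H(X)$, since the walk must generate about $m$ bits of entropy. The $\ell^2$ mixing time, which is $O(m\,t_{\rm rel})$, is an upper bound. All three can be far from the truth at once.

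**Example 1.2.** Write $G=\mathbb F_2^k\times\mathbb F_2^{m-k}$ with $k=\lfloor\sqrt m\rfloor$. Let $Y$ be uniform on a multiset of $O(k)$ vectors in $\mathbb F_2^k$ whose nontrivial Fourier coefficients have modulus at most $1/2$ [AR94]. Let $X=0$ with probability $1/2$, and otherwise let $X=(Y,U')$ with $U'$ uniform and independent of $Y$.

The nontrivial Fourier coefficients of $X$ lie in $[1/4,3/4]$. Both lower bounds are therefore $O(1)$, and the $\ell^2$ mixing time is of order $m$. The true mixing time lies between $k/\log k$ and $k$, up to constants. Indeed, the first block gains only $O(\log k)$ bits per step and mixes in $O(k)$ steps, while the second block is uniform after the first non-lazy step.

The obstacle in this example is a shortage of entropy in a quotient. Write $X/V$ for the image of $X$ in $G/V$, and measure entropy in bits.

**Definition 1.3 (Quotient entropy bound).**
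$$N(X):=\max_{V\subsetneq G}\ \frac{\operatorname{codim}V}{H(X/V)},$$
where the maximum is over proper subspaces.

This quantity depends on a single step of the walk, and it is easily seen to bound the mixing time from below. It is much less clear that nothing else can delay mixing.

**Question 1.4.** *Does $N(X)$ determine $t_{\rm mix}(X)$, up to logarithmic factors, for every $X$?*

An answer requires understanding how entropy grows under repeated addition. For any random vectors and any subspace $V$,
$$H(X_1+\dots+X_n)\le \dim V+\sum_{i=1}^nH(X_i/V).\tag{1}$$
The polynomial Freiman–Ruzsa (PFR) theorem [GGMT25] gives a converse when $H(X+X')$ is close to $H(X)$. It is not directly informative if, for example, $H(S_n)$ grows like $n^{0.9}H(X)$.

**Question 1.5.** *For independent summands, is (1) nearly an equality for the best $V$?*

We answer both questions positively and identify the exact order of the logarithmic losses.

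## 2 Our results

The symbols $c$ and $C$ denote positive absolute constants, and $\lesssim,\gtrsim,\asymp$ hide such constants. Logarithms are to base 2.

### 2.1 Mixing time

**Theorem 2.1 (Mixing time of an arbitrary walk).** *Let $X$ be a random vector in $\mathbb F_2^m$ and let $N=N(X)$. Then*
$$\frac N6\ \le\ t_{\rm mix}(X)\ \le\ C\,N\log(2N)\log(2m).$$
*More generally, $t_{\rm mix}(X,\varepsilon)\le CN\log(2N)\log(2m/\varepsilon)$ for all $\varepsilon\in(0,1)$.*

No symmetry, laziness or sparsity is assumed. Note that $\log m=\log\log|G|$. For every $m$ and every $N\ge2$, there is a walk attaining the upper bound up to a constant (Example 9.1). The lower bound is also attained (Example 9.2). Theorem 2.1 is thus the best possible upper estimate in terms of $N$ and $m$.

### 2.2 Entropy of a sum

The next result is dimension-free and allows the summands to have different laws.

**Theorem 2.2 (Entropy of a sum).** *Let $X_1,\dots,X_n$ be independent random vectors in $\mathbb F_2^m$. Then*
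$$H(X_1+\dots+X_n)\ \ge\ \min_{V}\Big\{\frac13\dim V+\frac{c}{\log(2n)}\sum_{i=1}^nH(X_i/V)\Big\}.$$

Together with (1), this determines the entropy of the sum within a factor $O(\log 2n)$. The term $\log(2n)$ in the displayed inequality cannot be replaced by $o(\log n)$, even if $1/3$ is replaced by a smaller constant (Example 9.1).

### 2.3 Applications

Let $A\subseteq\mathbb F_2^m$ be a spanning set containing $0$, and let $\operatorname{diam}(A)$ be the least $n$ with $nA=\mathbb F_2^m$. This is the diameter of the Cayley graph of $A$.

**Corollary 2.3 (Mixing in nearly diameter time).** *Let $d=\operatorname{diam}(A)$. Every $X$ supported on $A$ has $t_{\rm mix}(X)\ge d/2$. Some $X$ supported on $A$ has $t_{\rm mix}(X)\lesssim d\log(2d)\log(2m)$.*

**Corollary 2.4 (Dependent summands).** *Let $X_1,\dots,X_n$ be independent, and let $(\tilde X_1,\dots,\tilde X_n)$ be any coupling of their laws. Then*
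$$H(\tilde X_1+\dots+\tilde X_n)\lesssim\log(2n)\,H(X_1+\dots+X_n).$$

**Corollary 2.5 (Summands of different entropies).** *Let $X,Y$ be independent with $H(X+Y)\le H(Y)+K$, where $0<K\le H(Y)$. Then there is a subspace $V$ with*
$$\dim V\le 6H(Y)\qquad\text{and}\qquad H(X/V)\lesssim K\log\big(2H(Y)/K\big).$$

## 3 Related work

Fourier methods for walks on groups are developed in [Dia88]. Aldous and Diaconis [AD85] initiated the study of walks with random generators. Dou and Hildebrand [DH96] treated large generating sets, and Wilson [Wil97] treated $\mathbb F_2^m$. The closest precedent for Theorem 2.1 is due to Hermon and Olesker-Taylor [HO21]. They locate the cutoff for almost all generating sets of an abelian group using entropic times associated with the quotients $G/\gamma G$. For prescribed generators, recent work addresses cutoff [BHS26] and geometric bounds on mixing times [HHS26]. We know of no earlier estimate that is accurate within logarithmic factors for all step distributions on $\mathbb F_2^m$. A result of similar shape is the reverse Minkowski theorem [RS24], under which determinants of quotient lattices control the smoothing parameter of a lattice up to a logarithmic factor.

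Theorem 2.2 belongs with inverse Littlewood–Offord theorems [TV09] and inverse theorems for entropy [Tao10, Hoc14]. The closest work is that of Cohen and Zakharov [CZ25]. They show that, for a fixed number of summands, entropy becomes additive up to a relative error $\varepsilon$ modulo a subspace whose dimension is $O_\varepsilon(1)$ times the entropy. Park [Par26] proves that the optimal coefficient in such an entropy quotient theorem is exponential in $1/\varepsilon$. The preprint [Ene26, Theorem 29] deduces from [CZ25] a subspace explaining controlled entropy growth of an $r$-fold sum. Iterating these results over dyadic scales is a possible route to weaker forms of Theorem 2.2. We do not use them, and we do not see how they would give the sharp dependence on $n$.

Our only deep input is the entropic PFR theorem of Gowers, Green, Manners and Tao [GGMT25]. Lemma 6.1 is a form of the fibring lemma of [GMT23, GGMT25]. Lemma 6.2 is the "endgame" of [GGMT25], proved by the entropic Balog–Szemerédi–Gowers argument of [Tao10]. The operations $\pm$ and the submartingale viewpoint come from Arıkan's polarization [Ari09], which was previously combined with PFR in [ASSV24]. The need to replace a fibre-dependent subspace by a fixed one, which we meet in Lemma 8.1, also arises in [CZ25]. Our use of repeated noisy observations is an entropic counterpart of sifting [KM23].

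## 4 Preliminaries

**Notation.** Throughout, $G$ is a finite vector space over $\mathbb F_2$, and all random variables take finitely many values. The binary entropy function is $h_2$. For independent $A,B,B'$ in $G$, we have $H(A+B)\ge H(A)$, and the Kaimanovich–Vershik inequality [KV83] states that
$$H(A+B+B')-H(A+B)\le H(A+B')-H(A).\tag{2}$$

### 4.1 Sources

A *source* $\mathbf X=(X\mid Z)$ on $G$ is the joint law of a random vector $X\in G$ and *side information* $Z$. We identify sources that differ by a relabelling of $Z$. A random vector is a source with constant side information. Define
$$H(\mathbf X):=H(X\mid Z),\qquad D(\mathbf X):=\dim G-H(\mathbf X),\qquad \mathbf X/V:=(X/V\mid Z).$$
Here $\mathbf X/V$ is a source on $G/V$, so $D(\mathbf X/V)=\operatorname{codim}V-H(\mathbf X/V)$. Both $H$ and $D$ are non-increasing under quotients. For $G\ne0$, the *imbalance* of $\mathbf X$ is
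$$\eta(\mathbf X):=\max_{V\subsetneq G}\frac{D(\mathbf X/V)}{\operatorname{codim}V}\in[0,1].$$
It is also non-increasing under quotients.

Let $(X_i,Z_i)$ be independent copies of $(X,Z)$. Put
$$S_n(\mathbf X):=(X_1+\dots+X_n\mid Z_1,\dots,Z_n),\qquad s_n(\mathbf X):=H(S_n(\mathbf X)),$$
with $s_0=0$. The sequence $s_n$ is non-decreasing. The two *polar transforms* are
$$\mathbf X^+:=S_2(\mathbf X),\qquad \mathbf X^-:=(X_1\mid X_1+X_2,Z_1,Z_2).$$
The chain rule gives
$$H(\mathbf X^+)+H(\mathbf X^-)=2H(\mathbf X),\qquad H(\mathbf X^-)\le H(\mathbf X)\le H(\mathbf X^+).\tag{3}$$
For a word $w$ in the letters $+,-$, we obtain $\mathbf X^w$ by applying the letters from left to right.

A *refinement* of a source is obtained by enlarging its side information. The source $\mathbf Y^-$ refines $\mathbf Y$. If $\mathbf Y$ refines $S_k(\mathbf X)$, then $\mathbf Y^+$ refines $S_{2k}(\mathbf X)$. Induction on $|w|$ gives the following.

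**Fact 4.1.** *The source $\mathbf X^w$ refines $S_k(\mathbf X)$ for some $1\le k\le2^{|w|}$.*

### 4.2 Sources as channels

The *channel* of $\mathbf X$ maps an input $\theta\in G$ to the output $(\theta+X,Z)$. If $\Theta$ is uniform on $G$, then $\Theta+X$ is independent of $(X,Z)$. Hence
$$D(\mathbf X/V)=I(\Theta/V;\ \Theta+X,Z).\tag{4}$$
The $k$-fold *repetition* of $\mathbf X$ is
$$\mathbf X^{[k]}:=(X_1\mid X_1+X_2,\dots,X_1+X_k,Z_1,\dots,Z_k).$$
Up to relabelling of outputs, its channel consists of $k$ independent uses of the channel of $\mathbf X$ on the same input. In particular, $\mathbf X^{[2]}=\mathbf X^-$, and $(\mathbf X^{[k]})^{[l]}$ has the same channel as $\mathbf X^{[kl]}$.

The channel of $\mathbf Y^+$ can be simulated from one use of the channel of $\mathbf Y$, by adding independent noise. The channel of $\mathbf Y^-$ can be simulated from two uses. So the channel of $\mathbf X^w$ can be simulated from $2^{|w|}$ uses of the channel of $\mathbf X$. By (4) and data processing, we obtain the following.

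**Fact 4.2.** $\eta(\mathbf X^w)\le\eta(\mathbf X^{[2^{|w|}]})$.

For a subspace $V$, let $\tau$ choose a representative of each coset of $V$. The *restriction*
$$\mathbf X|_V:=(X+\tau(X/V)\mid X/V,Z)$$
is a source on $V$. Up to relabelling, its channel is that of $\mathbf X$ with inputs restricted to $V$.

### 4.3 The polynomial Freiman–Ruzsa theorem

For a random vector $F$ and a subspace $V$, define
$$\operatorname{def}(F,V):=H(F/V)+\big(\dim V-H(F\mid F/V)\big)=2H(F/V)+\dim V-H(F).\tag{5}$$
Both terms in the middle expression are nonnegative. The defect is twice the entropic Ruzsa distance from $F$ to the uniform law on $V$. Set $\operatorname{def}(F):=\min_V\operatorname{def}(F,V)$. For a source $\mathbf F=(F\mid Z)$, let $\operatorname{def}(\mathbf F)$ be the average over $z$ of the defect of the law of $F$ given $Z=z$. The minimizing subspace may thus depend on $z$.

**Fact 4.3 (Entropic PFR [GGMT25, Theorem 1.8], with both variables equal).** *If $F'$ is an independent copy of $F$, then*
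$$\operatorname{def}(F)\le11\big(H(F+F')-H(F)\big).$$

## 5 Proof sketch of Theorem 2.1

We track the imbalance, which starts at $\eta(X)=1-1/N$, through three phases.

**Reaching imbalance $1/2$.** This takes $O(N\log 2N)$ steps, by the entropy growth bound applied in every quotient. To prove that bound, suppose that $s_n$ is far below $nH(X)$. Then a fraction of order $1/\log n$ of the entropy per step is lost at some dyadic scale. At a scale where the loss is largest, boundedly many polar transforms expose a conditional law that is nearly uniform on a coset. We gain the entropy of this coset, pass to the quotient, and repeat.

**Reaching a small constant.** This takes boundedly many doublings of time, by PFR.

**Geometric decay.** PFR alone would now give decay that is only polynomial in time. We show instead that adding a vector $X$ of small imbalance shrinks the imbalance of any $Y$ by a constant factor. If it did not, then in some quotient $X+Y$ would be almost as far from uniform as $Y$. Repeated observations through the channel of $Y$ would then learn a constant fraction of the input while revealing little about an additional shift by $X$. This is impossible when $X$ is nearly uniform. The work lies in showing that repeated observations accumulate information at a linear rate, and polarization is used here a second time.

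## 6 Polarization

Both uses of polarization rest on the quantity
$$\Delta(\mathbf X):=H(\mathbf X^{+-})-H(\mathbf X^{-+}).$$
Take four independent copies $(X_i,Z_i)$, and put
$$P=X_1+X_2,\qquad Q=X_1+X_3,\qquad T=(X_1+X_2+X_3+X_4,\,Z_1,\dots,Z_4).$$
Then $\mathbf X^{+-}=(P\mid T)$ and $\mathbf X^{-+}=(Q\mid P,T)$.

**Lemma 6.1 (Fibring).** *We have $\Delta(\mathbf X)=I(P;Q\mid T)\ge0$, and*
$$H(\mathbf X^{+-})+H(\mathbf X^{--})=2H(\mathbf X^-)+\Delta(\mathbf X),\tag{6}$$
$$D(\mathbf X^{++})+D(\mathbf X^{-+})=2D(\mathbf X^+)+\Delta(\mathbf X).\tag{7}$$
*Moreover, $H(\mathbf X^{-+})\ge H(\mathbf X^-)$ and $D(\mathbf X^{-+})\ge D(\mathbf X^+)$.*

*Proof.* By symmetry $H(P\mid T)=H(Q\mid T)$, which gives the first claim. Identity (6) follows from (3) applied to $\mathbf X^-$, and (7) follows from (3) applied to $\mathbf X^+$. The bound on $H(\mathbf X^{-+})$ is part of (3). Finally, $H(\mathbf X^{-+})\le H(\mathbf X^{+-})\le H(\mathbf X^+)$. ∎

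**Lemma 6.2 (Endgame).** $\operatorname{def}(\mathbf X^{-+})\le33\,\Delta(\mathbf X)$.

*Proof.* All entropies below are conditional on $T$. Write $h=H(P)$ and $\Delta=\Delta(\mathbf X)$. Permuting the indices $1,2,3$ shows that each of $P$, $Q$ and $P+Q$ has entropy $h$. Also $H(Q\mid P)=h-\Delta$.

Given $(P,T)$, let $A,A'$ be independent samples from the conditional law of $Q$. Put $B=A+P$, $B'=A'+P$, and
$$R=A+A'+P=A+B'=A'+B.$$
The pair $(R,A)$ is a function of $(A,B')$, and $(R,B)$ is a function of $(A',B)$. So each pair has entropy at most $2h$. The triples $(R,A,B)$ and $(P,A,A')$ determine each other, so $H(R,A,B)=3h-2\Delta$. Submodularity gives
$$H(R)\le H(R,A)+H(R,B)-H(R,A,B)\le h+2\Delta.$$
Therefore
$$H(A+A'\mid P)-H(A\mid P)=H(R\mid P)-(h-\Delta)\le3\Delta.$$
Apply Fact 4.3 for each value of $(P,T)$ and average. ∎

**Lemma 6.3 (Fast polarization).** *Let $(\varphi,\Phi)$ be either of the pairs*
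$$\varphi(\mathbf X)=H(\mathbf X^-),\ \ \Phi=H\qquad\text{or}\qquad\varphi(\mathbf X)=D(\mathbf X^+),\ \ \Phi=D.$$
*Suppose that $\varphi(\mathbf X)\ge\varepsilon\Phi(\mathbf X)>0$. Then there is an integer $0\le j\le140\log(1/\varepsilon)$ such that a uniformly random word $w$ of length $j$ satisfies*
$$\mathbb E\big[\varphi(\mathbf X^w)-66\,\Delta(\mathbf X^w)\big]\ge\varphi(\mathbf X)/3.$$

*Proof.* Let $x_j$ and $\Delta_j$ be the averages of $\varphi(\mathbf X^w)$ and $\Delta(\mathbf X^w)$ over words of length $j$. By (3), we have $\varphi\le\Phi$, and the average of $\Phi(\mathbf X^w)$ equals $\Phi(\mathbf X)$. Hence $x_j\le x_0/\varepsilon$. By (6) or (7),
$$x_{j+1}=x_j+\Delta_j/2.$$
While $\Delta_j>x_j/100$, the sequence $x_j$ grows by a factor of at least $1.005$ per step. So there is a first $j$ with $\Delta_j\le x_j/100$, and $1.005^j\le1/\varepsilon$. This gives the bound on $j$. For this $j$, we have $x_j-66\Delta_j\ge x_j/3\ge x_0/3$. ∎

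## 7 Entropy growth: Proof of Theorem 2.2

Define the *gain* of a source $\mathbf F=(F\mid Z)$ by $g(\mathbf F):=H(\mathbf F)-\operatorname{def}(\mathbf F)$. Writing $F_z$ for the conditional law, (5) gives
$$g(\mathbf F)=\mathbb E_z\max_V\big\{2H(F_z\mid F_z/V)-\dim V\big\}\ge0.\tag{8}$$
Lemmas 6.1 and 6.2 show that every source $\mathbf Y$ satisfies
$$g(\mathbf Y^{-+})\ge H(\mathbf Y^-)-33\,\Delta(\mathbf Y).\tag{9}$$

### 7.1 Finding and removing a coset

Set $J:=933$.

**Lemma 7.1 (Finding a coset).** *If $H(\mathbf X^{+-})\le2H(\mathbf X^-)$, then there is a word $w$ with $|w|\le J$ and $g(\mathbf X^w)\ge H(\mathbf X^-)/300$.*

*Proof.* Let $h=H(\mathbf X^-)$. By (6) and the hypothesis, $\Delta(\mathbf X)\le H(\mathbf X^{--})$.

If $H(\mathbf X^{--})\le h/100$, then (9) gives $g(\mathbf X^{-+})\ge0.67h$.

Otherwise, apply the first form of Lemma 6.3 to $\mathbf Y=\mathbf X^-$ with $\varepsilon=1/100$. It gives a word $u$ with $|u|\le930$ and
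$$H(\mathbf Y^{u-})-66\Delta(\mathbf Y^u)\ge H(\mathbf Y^-)/3>h/300.$$
By (9), the source $\mathbf Y^{u-+}=\mathbf X^{-u-+}$ has gain at least $h/300$. ∎

**Lemma 7.2 (Removing a coset).** *Suppose that $\mathbf F$ refines $S_k(\mathbf X)$ and that $n\ge k$. Then there is a random subspace $V$ with*
$$s_n(\mathbf X)\ge\tfrac12g(\mathbf F)+\mathbb E_V\big[\tfrac12\dim V+s_{n-k}(\mathbf X/V)\big].$$

*Proof.* Write $\mathbf F=(F\mid Z)$, and let $(R\mid Z')$ be an independent copy of $S_{n-k}(\mathbf X)$. Since $\mathbf F$ is a refinement,
$$s_n(\mathbf X)\ge H(F+R\mid Z,Z').$$
Fix $z$, and let $V=V_z$ attain the maximum in (8). By the chain rule,
$$\begin{aligned}H(F_z+R\mid Z')&=H\big((F_z+R)/V\mid Z'\big)+H\big(F_z+R\mid (F_z+R)/V,\,Z'\big)\\&\ge s_{n-k}(\mathbf X/V)+H(F_z\mid F_z/V).\end{aligned}$$
The inequality follows by conditioning the first term on $F_z$ and the second on $R$. Now average over $z$ and use (8). ∎

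### 7.2 Identically distributed summands

**Proposition 7.3.** *Let $c_0:=2^{-J}/600$. For every source $\mathbf X$, every $M\ge1$ and every integer $0\le n\le M$,*
$$s_n(\mathbf X)\ge\min_V\Big\{\frac12\dim V+\frac{c_0\,n}{\log(2M)}H(\mathbf X/V)\Big\}.$$

*Proof.* Fix $M$ and put $L=\log(2M)\ge1$. We induct on $n$, simultaneously for all spaces and sources. Write $h=H(\mathbf X)$ and $s_n=s_n(\mathbf X)$. If $s_n\ge c_0nh/L$, take $V=0$; this includes the case $n=0$. We may therefore assume that $s_n<c_0nh/L$, which forces $h>0$.

*Step 1: Choosing a scale.* Let
$$\sigma_j=s_{2^j}/2^j,\qquad\beta_j=\sigma_j-\sigma_{j+1}.$$
By (3), the source $\mathbf Y_j=S_{2^j}(\mathbf X)$ satisfies $H(\mathbf Y_j^-)=2^{j+1}\beta_j$.

Put $\ell=\lfloor\log n\rfloor$ and $r=\ell-J$. For $\max(0,r)\le j\le\ell$,
$$\sigma_j\le s_n/2^j<2^{J+1}c_0h/L<h/(2L).$$
Since $\sigma_0=h$, it follows that $r\ge1$. We also have
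$$\sum_{j<r}\beta_j=h-\sigma_r>h/2,\qquad r\le L,\qquad\beta_r\le\sigma_r<h/(2L).$$
Choose $j\in\{0,\dots,r\}$ maximizing $\beta_j$. Then $\beta_j>h/(2L)$, so $j<r$ and $\beta_{j+1}\le\beta_j$.

*Step 2: Finding a coset.* The last inequality says that $H(\mathbf Y_j^{+-})\le2H(\mathbf Y_j^-)$. By Lemma 7.1 and Fact 4.1, there is a source $\mathbf F$ that refines $S_k(\mathbf X)$ for some $1\le k\le2^{j+J}\le n$ and satisfies
$$\tfrac12g(\mathbf F)\ge\frac{2^{j+1}\beta_j}{600}\ge\frac{2^jh}{600L}\ge\frac{c_0kh}{L}.$$

*Step 3: Passing to a quotient.* Let $V$ be the random subspace from Lemma 7.2. The induction hypothesis on $G/V$ gives a subspace $W\supseteq V$ with
$$s_{n-k}(\mathbf X/V)\ge\tfrac12(\dim W-\dim V)+\frac{c_0(n-k)}LH(\mathbf X/W).$$
Since $h\ge H(\mathbf X/W)$, Lemma 7.2 yields
$$s_n\ge\mathbb E\Big[\tfrac12\dim W+\frac{c_0n}LH(\mathbf X/W)\Big].$$
The average is at least the minimum over $W$. ∎

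### 7.3 General summands

*Proof of Theorem 2.2.* Let $I$ be uniform on $\{1,\dots,n\}$ and independent of the $X_i$. The source $\mathbf X=(X_I\mid I)$ satisfies
$$nH(\mathbf X/V)=\sum_iH(X_i/V).$$
By Proposition 7.3 with $M=n$, it suffices to prove that
$$s_n(\mathbf X)\le\tfrac32H(X_1+\dots+X_n).$$

For $k\in\mathbb Z_{\ge0}^n$, let $f(k)$ be the entropy of an independent sum containing $k_i$ copies of each $X_i$. Then $s_n(\mathbf X)=\mathbb Ef(K)$, where $K$ is the vector of counts in $n$ uniform draws from $\{1,\dots,n\}$. Let $\mathbf 1$ be the all-ones vector, and put $\delta_i=f(\mathbf 1)-f(\mathbf 1-e_i)$. By (2),
$$\delta_i\le H(X_1+\dots+X_i)-H(X_1+\dots+X_{i-1}),$$
so $\sum_i\delta_i\le f(\mathbf 1)$.

Again by (2), adding a copy of $X_i$ to a sum that already contains a copy of every summand raises the entropy by at most $\delta_i$. Hence
$$f(k)\le f(\max(k,\mathbf 1))\le f(\mathbf 1)+\sum_i(k_i-1)_+\,\delta_i.$$
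Since $\mathbb EK_i=1$, we have $\mathbb E(K_i-1)_+=\mathbb P(K_i=0)\le1/2$. Thus $\mathbb Ef(K)\le\frac32f(\mathbf 1)$. ∎

## 8 The nearly uniform regime

This section proves the contraction used in the last phase of mixing.

**Proposition 8.1 (Contraction of imbalance).** *There is an absolute constant $\kappa>0$ with the following property. If $X$ and $Y$ are independent random vectors and $\eta(X)\le\kappa$, then $\eta(X+Y)\le(1-\kappa)\eta(Y)$.*

We first prove three lemmas.

### 8.1 From varying subspaces to a fixed one

The subspace supplied by Lemma 6.2 depends on the side information. For a source of the form $\mathbf Y^+$, that side information has two independent halves. This lets us extract a single subspace.

**Lemma 8.1.** *Every source $\mathbf Y$ on $G\ne0$ satisfies*
$$2\,\eta(\mathbf Y)\,D(\mathbf Y)\ge D(\mathbf Y^+)-2\operatorname{def}(\mathbf Y^+).$$

*Proof.* Let $Y_z$ denote the conditional laws of $\mathbf Y$. For each $z'$, choose a subspace $A=A_{z'}$ maximizing
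$$\operatorname{codim}A-2H(Y_{z'}/A).$$
Comparison with $G$ shows that the maximum is nonnegative. Therefore
$$\operatorname{codim}A\le2D(Y_{z'}/A)\le2D(Y_{z'}).\tag{10}$$
For any subspace $V$, comparison with $A\cap V$ gives
$$\operatorname{codim}V-\operatorname{codim}(A+V)=\operatorname{codim}(A\cap V)-\operatorname{codim}A\le2H(Y_{z'}/V).\tag{11}$$
Here we used $H(Y_{z'}/(A\cap V))\le H(Y_{z'}/A)+H(Y_{z'}/V)$.

Now fix $z$ as well, and let $F=Y_z+Y_{z'}$ be an independent sum. Choose $V$ attaining $\operatorname{def}(F)$, and put $a=H(F/V)$. Both $H(Y_z/V)$ and $H(Y_{z'}/V)$ are at most $a$. By (5),
$$a\le\operatorname{def}(F),\qquad\operatorname{codim}V=D(F)+2a-\operatorname{def}(F).$$
Using (11), we obtain
$$D(Y_z/A)\ge D\big(Y_z/(A+V)\big)\ge\operatorname{codim}(A+V)-a\ge\operatorname{codim}V-3a\ge D(F)-2\operatorname{def}(F).$$

The subspace $A$ does not depend on $z$. So the average of the left side over $z$ is $D(\mathbf Y/A)$, which is at most $2\eta(\mathbf Y)D(Y_{z'})$ by (10). Averaging over an independent $z'$ finishes the proof. ∎

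**Lemma 8.2.** *If $D(\mathbf W^+)\ge\varepsilon D(\mathbf W)>0$, then $\eta(\mathbf W^{[2^i]})\ge\varepsilon/12$ for some integer $1\le i\le1+140\log(1/\varepsilon)$.*

*Proof.* Take $j$ from the second form of Lemma 6.3. Put $i=j+1$ and $\eta_*=\eta(\mathbf W^{[2^i]})$. For a word $w$ of length $j$, let $\mathbf Y=\mathbf W^{w-}$. Fact 4.2 gives $\eta(\mathbf Y)\le\eta_*$, and (3) gives $D(\mathbf Y)\le2D(\mathbf W^w)$. By Lemmas 8.1, 6.1 and 6.2,
$$4\eta_*D(\mathbf W^w)\ge D(\mathbf W^{w-+})-2\operatorname{def}(\mathbf W^{w-+})\ge D(\mathbf W^{w+})-66\Delta(\mathbf W^w).$$
Averaging over $w$ gives $4\eta_*D(\mathbf W)\ge\varepsilon D(\mathbf W)/3$. ∎

### 8.2 Information from repeated observations

Let $Y$ be a random vector in $G$, with independent copies $Y_1,Y_2,\dots$. For a subspace $V$, let $\Theta_V$ be uniform on $V$ and independent of these copies. Define
$$R_k(V):=I(\Theta_V;\ \Theta_V+Y_1,\dots,\Theta_V+Y_k)=D\big((Y|_V)^{[k]}\big).$$
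The observations are conditionally independent given $\Theta_V$, so $R_k(V)\le kR_1(V)$. For $V'\subseteq V$, the chain rule, translation invariance and (4) give
$$R_k(V)-R_k(V')=D\big((Y|_V)^{[k]}/V'\big)\ge0.\tag{12}$$
In particular, $R_1(V)=D(Y)-D(Y/V)$.

**Lemma 8.3 (Linear accumulation).** *Let $m=\dim G$ and $h=D(Y)>0$, and suppose that $\eta(Y)\le2h/m$. Then there is an integer $1\le n\le m/h$ with $R_n(G)\ge c_1m$, where $c_1:=2^{-416}$.*

*Proof.* If $h\ge m/16$, take $n=1$. Otherwise, let $n=2^\ell$ be the power of two with
$$\frac m{32h}<n\le\frac m{16h}.$$
Choose a subspace $V$ minimizing
$$\Psi(V):=\operatorname{codim}V+\sum_{j=0}^{\ell}2^{(\ell-j)/2}R_{2^j}(V).$$
Since $R_{2^j}(G)\le2^jh$, we have $\Psi(G)\le4nh\le m/4$. Hence $\operatorname{codim}V\le m/4$, and
$$R_1(V)=h-D(Y/V)\ge h-\frac{2h}m\cdot\frac m4=\frac h2.\tag{13}$$

Let $\mathbf W_j=(Y|_V)^{[2^j]}$, so that $D(\mathbf W_j)=R_{2^j}(V)>0$. For $V'\subsetneq V$, the inequality $\Psi(V')\ge\Psi(V)$ and (12) show that
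$$2^{(\ell-j)/2}D(\mathbf W_j/V')\le\dim V-\dim V'.$$
That is,
$$\eta(\mathbf W_j)\le2^{-(\ell-j)/2}\qquad(0\le j\le\ell).\tag{14}$$

For $j<\ell$, put $\varepsilon_j=D(\mathbf W_j^+)/D(\mathbf W_j)\in[0,1]$. By (3),
$$R_{2^{j+1}}(V)=D(\mathbf W_j^-)=2(1-\varepsilon_j/2)\,R_{2^j}(V).\tag{15}$$

We claim that the $\varepsilon_j$ have bounded sum. Suppose that $\varepsilon_j>0$, and put $u=\log(1/\varepsilon_j)$. Lemma 8.2 gives $i\le1+140u$ with $\eta(\mathbf W_{j+i})\ge\varepsilon_j/12$. There are two cases.

- If $j+i>\ell$, then $\ell-j\le140u$.
- If $j+i\le\ell$, then (14) gives $\ell-j\le i+2u+2\log12\le142u+9$.

In both cases $\varepsilon_j\le2\cdot2^{-(\ell-j)/142}$. Summing the geometric series gives $\sum_{j<\ell}\varepsilon_j\le410$.

Finally, $1-x/2\ge2^{-x}$ on $[0,1]$. By (12), (13) and (15),
$$R_n(G)\ge R_n(V)\ge2^{-410}\,n\,\frac h2\ge2^{-416}m.\qquad∎$$

### 8.3 Proof of Proposition 8.1

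Set $\kappa=c_1/4$ and $\lambda=\eta(Y)$. Suppose that $\eta(X+Y)>(1-\kappa)\lambda$. Replace $G$ by a quotient attaining $\eta(X+Y)$, and let $m\ge1$ be its dimension. In this quotient, with $h=D(Y)$,
$$(1-\kappa)\lambda m<D(X+Y)\le h\le\lambda m,\qquad\eta(Y)\le\lambda,\qquad D(X)\le\kappa m.$$
It follows that $h>0$, that $\eta(Y)\le2h/m$, and that
$$I(X;X+Y)=h-D(X+Y)\le\kappa h.$$

Take $n$ from Lemma 8.3. Let $\Theta$ be uniform on $G$, let $\Theta,X,Y_1,\dots,Y_n$ be independent, and put
$$O=(\Theta+X+Y_1,\dots,\Theta+X+Y_n).$$
Since $\Theta+X$ is uniform, and $O$ depends on $(\Theta,X)$ only through this sum,
$$c_1m\le R_n(G)=I(\Theta,X;O)=I(\Theta;O)+I(X;O\mid\Theta).$$
Data processing bounds the first term:
$$I(\Theta;O)\le I(\Theta;\Theta+X)=D(X)\le\kappa m.$$
Conditional independence bounds the second:
$$I(X;O\mid\Theta)=I(X;X+Y_1,\dots,X+Y_n)\le nI(X;X+Y)\le\kappa nh\le\kappa m.$$
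Thus $c_1\le2\kappa=c_1/2$, a contradiction. ∎

## 9 Mixing time: Proofs and examples

### 9.1 Proof of Theorem 2.1

**Lower bound.** Suppose that $\mathrm{TV}(S_n,U)\le1/4$, and let $V$ have codimension $r\ge1$. Couple $S_n/V$ and $U/V$ so that they differ with probability at most $1/4$. Fano's inequality gives
$$nH(X/V)\ge H(S_n/V)\ge r-h_2(1/4)-\tfrac14\log(2^r-1)\ge r/6.$$
The last step uses $h_2(1/4)<0.82$, with the cases $r=1$ and $r\ge2$ checked separately. Hence $n\ge N/6$.

**Upper bound.** We may assume that $N<\infty$, and we note that $N\ge1$.

*Phase 1.* Choose an integer $n_1\lesssim N\log(2N)$ with $c_0n_1/\log(2n_1)\ge N/2$. Fix a proper subspace $W$. Apply Proposition 7.3 on $G/W$ with $M=n=n_1$, and use $H(X/V)\ge\operatorname{codim}V/N$. This gives
$$H(S_{n_1}/W)\ge\min_{V\supseteq W}\Big\{\tfrac12(\dim V-\dim W)+\tfrac12\operatorname{codim}V\Big\}=\tfrac12\operatorname{codim}W.$$
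Thus $\eta(S_{n_1})\le1/2$.

*Phase 2.* Suppose that $\eta(Y)\le1/2$, and let $Y'$ be an independent copy of $Y$. For every $V$ we have $2H(Y/V)\ge\operatorname{codim}V$, so (5) gives $\operatorname{def}(Y,V)\ge D(Y)$. By Fact 4.3,
$$D(Y)\le11\big(D(Y)-D(Y+Y')\big).$$
The same argument applies in every quotient, so $\eta(Y+Y')\le\frac{10}{11}\eta(Y)$. A bounded number of doublings therefore gives $n_2\lesssim n_1$ with $\eta(S_{n_2})\le\kappa$.

*Phase 3.* By Proposition 8.1 and induction, $\eta(S_{tn_2})\le(1-\kappa)^t$. Hence
$$D(S_{tn_2})\le m(1-\kappa)^t.$$
For $t=\lceil\kappa^{-1}\ln(m/\varepsilon^2)\rceil$, this is at most $\varepsilon^2$. Pinsker's inequality then gives $\mathrm{TV}(S_{tn_2},U)\le\varepsilon$. ∎

### 9.2 Tightness

**Example 9.1 (The logarithms are necessary).** Let $X$ have independent $\mathrm{Ber}(p)$ coordinates, where $0<p\le1/4$. If $\operatorname{codim}V=r$, then some $r$ standard basis vectors are independent modulo $V$. Conditioning on the other coordinates shows that $H(X/V)\ge rh_2(p)$, with equality for $V=0$. Thus
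$$N=1/h_2(p),\qquad N\log(2N)\asymp1/p.$$
Every value $N\ge2$ arises in this way.

The coordinates of $S_n$ are independent $\mathrm{Ber}((1-b)/2)$, where $b=(1-2p)^n$. A single coordinate gives $\mathrm{TV}(S_n,U)\ge b/2$. Chebyshev's inequality for the Hamming weight gives $\mathrm{TV}(S_n,U)\ge1-8/(mb^2)$. Therefore
$$t_{\rm mix}(X)\gtrsim\frac{\log(2m)}p\asymp N\log(2N)\log(2m).$$

For Theorem 2.2, take $m=1$ and $p=\delta/n$, where $\delta$ is a small constant. Then $H(S_n)\le h_2(\delta)$, which rules out $V=G$. On the other hand, $nH(X)\ge\delta\log n$. So the choice $V=0$ requires a denominator of order $\log n$.

**Example 9.2 (The lower bound is attained).** Let $X$ be uniform with probability $p\le1/2$ and zero otherwise, and suppose that $m\ge\log(e/p)$. Then $H(X)\le h_2(p)+pm\le2pm$, so $N\ge1/(2p)$. Since $\mathrm{TV}(S_n,U)\le(1-p)^n$, we obtain $t_{\rm mix}(X)\asymp N\asymp1/p$.

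### 9.3 Proofs of the corollaries

*Proof of Corollary 2.3.* If $\mathrm{TV}(S_n,U)\le1/4$, then $nA$ contains more than half of $G$. Hence $2nA=G$, and $n\ge d/2$.

For the second claim, fix a representation $u=a_1(u)+\dots+a_d(u)$ of each $u\in G$, with $a_i(u)\in A$. Let $X=a_I(U)$, where $I$ is uniform on $\{1,\dots,d\}$ and independent of $U$. Subadditivity and concavity of entropy give
$$\operatorname{codim}V=H(U/V)\le\sum_iH(a_i(U)/V)\le d\,H(X/V).$$
So $N(X)\le d$, and Theorem 2.1 applies. ∎

*Proof of Corollary 2.4.* Inequality (1) holds for every coupling. Apply it with the minimizing subspace from Theorem 2.2. ∎

*Proof of Corollary 2.5.* Let $n=\lfloor H(Y)/K\rfloor\ge1$. By (2),
$$H(S_n)\le H(Y+S_n)\le H(Y)+nK\le2H(Y).$$
Theorem 2.2 gives a subspace $V$ with $\dim V\le6H(Y)$ and
$$\frac{c\,n}{\log(2n)}H(X/V)\le2H(Y)\le4nK.\qquad∎$$

## 10 Discussion

We have shown that a shortage of entropy in some quotient accounts for the mixing time of every random walk on $\mathbb F_2^m$, up to two logarithmic factors that are both necessary. The constants in our bounds are absolute but enormous, and we made no attempt to improve them. The results concern the order of the mixing time and do not address cutoff.

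Lemma 6.2 uses characteristic two in an essential way. It would be interesting to extend the results to $\mathbb F_p^m$ for odd $p$. For cyclic groups of large prime order there are no useful quotients, so a different family of obstructions is needed. We also do not know how well $N(X)$ can be approximated efficiently from a succinct description of $X$.
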